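\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fw}{\mathfrak w}
\newcommand{\D}{\mathrm d}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Equidistribution with polynomial exponents]
{Effective equidistribution on arbitrary nilmanifolds with polynomial exponents}
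\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orbit of a Diophantine nilflow, on an arbitrary compact
nilmanifold, equidistributes at a power speed whose exponent decays only
polynomially with the dimension $d$ and the number of steps $k$. More generally,
the quantitative Leibman theorem of Green and Tao holds with exponent
$d(k+2)^4$ for polynomial sequences of degree $k$. The main new tool is an
essentially sharp estimate for the volume of tubular neighbourhoods of closed
orbits. It comes from a concavity property of entropy, and from a rescaling in
which the metric is repeatedly replaced by the midpoint of two of its translates.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

This paper concerns the way in which the speed of equidistribution of nilflows
deteriorates as the nilmanifold becomes more complicated. The model problem is
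that of Weyl sums of degree $k$. There, differencing saves the power $2^{1-k}$
of the length, while Vinogradov's method saves a power which decays
\emph{polynomially} in $k$. On a general nilmanifold, B.~Green and
T.~Tao~\cite{GT} proved the analogue of the first bound. We prove an analogue of
the second.

L.~Flaminio and G.~Forni~\cite{FF14} obtained a polynomially decaying exponent
for almost all points of quasi-Abelian nilmanifolds, and they suggested that
neither restriction should be necessary. They return to the filiform case
in~\cite{FF23}. M.~Kim~\cite{Kim} treated almost all points for Lie algebras
satisfying a transversality condition, and all points of a $3$-step triangular
nilmanifold. He lists the extensions to all points and to all nilmanifolds as
open problems. Our bounds hold for \emph{all points} of \emph{all nilmanifolds}.

\smallskip
Let $G$ be a connected, simply connected nilpotent Lie group of dimension $d$,
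let $\Gamma$ be a lattice, and let $\mu_M$ be the invariant probability measure
on $M=\Gamma\backslash G$. A Euclidean norm on the Lie algebra $\fg$ gives a
left-invariant metric on $G$, hence a metric on $M$. We write
$\Vert f\Vert_{\Lip}$ for the sum of the uniform norm and the Lipschitz constant
of $f$. A \emph{horizontal character} is a linear form $\eta$ on $\fg$ which
vanishes on $[\fg,\fg]$ and is integral on $\log\Gamma$. We put
$\eta(g)=\eta(\log g)$ for $g\in G$. A vector $X\in\fg$ is \emph{Diophantine of
exponent $\nu\ge0$} if, for some $c>0$,
\[
 |\eta(X)|\ge c\,|\eta|^{-\nu}\quad\text{for all horizontal characters }\eta\ne0 .
\]
This is a condition on the projected toral flow only. It holds for almost all $X$
if $\nu>d_1-1$, where $d_1=\dim\fg/[\fg,\fg]$.

\begin{theorem}\label{thm:flows}
Let $M$ be a $k$-step nilmanifold of dimension $d$, and let $X$ be Diophantine of
exponent $\nu$. There is $C>0$ such that, for every Lipschitz function $f$, every
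$x\in M$ and every $T\ge1$,
\[
 \Big|\frac1T\int_0^Tf(x\exp tX)\,\D t-\int_Mf\,\D\mu_M\Big|
 \le C\,T^{-\frac1{(1+\nu)\,d\,(k+2)^4}}\,\Vert f\Vert_{\Lip}.
\]
\end{theorem}

We derive this from an inverse theorem, which needs no Diophantine hypothesis. A
\emph{filtration of degree $k\ge 1$} is a chain of rational ideals
$\fg=\fg^{(0)}=\fg^{(1)}\supset\dots\supset\fg^{(k+1)}=0$ with
$[\fg^{(i)},\fg^{(j)}]\subset\fg^{(i+j)}$. The associated \emph{polynomial
sequences} are the maps $g(n)=\exp\sum_{i=0}^kn^iX_i$ with $X_i\in\fg^{(i)}$. We
write $\Vert\cdot\Vert_\Z$ for the distance to $\Z$.

\begin{theorem}\label{thm:main}
Let $M$ be a nilmanifold of dimension $d$ with a filtration of degree $k$, and put
\[
 A=d\,(k+2)^4 .
\]
There is $C>0$ with the following property. Let $0<\delta\le1$, let
$N\ge C\delta^{-A}$, and let $g$ be a polynomial sequence such that, for some
Lipschitz function $f\neq0$,
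\[
 \Big|\frac1N\sum_{n=0}^{N-1}f(\Gamma g(n))-\int_Mf\,\D\mu_M\Big|
 \ge\delta\Vert f\Vert_{\Lip}.
\]
Then there is a horizontal character $\eta$ with $0<|\eta|\le C\delta^{-A}$ such
that the coefficients of $\eta(g(n))=\sum\alpha_in^i$ satisfy
$\Vert\alpha_i\Vert_\Z\le C\delta^{-A}N^{-i}$ for $1\le i\le k$.
\end{theorem}

On triangular nilmanifolds the theorem gives bounds for exponential sums with
nested integer parts.

\begin{corollary}\label{cor:brackets}
Let $\alpha\in\R^k$ satisfy $\Vert m\cdot\alpha\Vert_\Z\ge c|m|^{-\nu}$ for some
$c>0$ and all $m\in\Z^k\setminus\{0\}$. Put $b_1(n)=\alpha_1n$ and
$b_i(n)=\alpha_in\lfloor b_{i-1}(n)\rfloor$. There is $C>0$ such that, for all
$N\geq1$,
\[
 \Big|\sum_{n=0}^{N-1}e^{2\pi\imath b_k(n)}\Big|
 \le C\,N^{1-\frac1{(1+\nu)(k+2)^6}} .
\]
\end{corollary}

With an unspecified exponent $A(d,k)$, Theorem~\ref{thm:main} is the quantitative
Leibman theorem of~\cite{GT}. Tao and J.~Ter\"av\"ainen~\cite{TT} quantified that
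argument and asked for exponents polynomial in the dimension. J.~Leng~\cite{Leng}
obtained the exponent $O_k(d^{O_k(1)})$. These proofs lower the degree by the van
der Corput inequality, each use of which squares $\delta$, so they lose at least
exponentially in $k$. Our exponent is polynomial in $k$ and linear in $d$.

The factor $d$ cannot be removed. If $f$ is the distance to an orbit segment of
length $T$, then $\int f\,\D\mu_M\gg T^{-1/(d-1)}$. So the exponent in
Theorem~\ref{thm:flows} cannot exceed $1/(d-1)$. Taking $\nu=d_1-1$, we see that
Theorem~\ref{thm:main} requires $A\ge(d-1)/d_1$, which is $\gg_kd^{1-1/k}$ for
free nilpotent groups.

We make no claim of optimality in $k$. For ordinary Weyl sums, the saving
$1/k(k-1)$ given by~\cite{BDG,Woo} is much better than ours, and the exponents
of~\cite{FF14,Kim} are better where they apply. Also, unlike~\cite{Leng}, we do
not track the dependence of $C$ on the nilmanifold.

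\medskip
The proof rests on a geometric result which is essentially sharp. By a
\emph{closed orbit} we mean a closed orbit $Y=xL$ of a connected subgroup $L$. We
write $\vol(Y)$ for its Riemannian volume, and $E^r$ for the open
$r$-neighbourhood of a set $E$. The set $Y^r$ is small whenever $Y$ lies in a
proper closed orbit of small volume. It turns out that there is no other
obstruction.

\begin{theorem}\label{thm:tubes}
For every nilmanifold $M$ and every $\varepsilon>0$ there is $C>0$ such that, for
all closed orbits $Y$ and all $r\in(0,1]$,
\[
 C^{-1}r^\varepsilon\,V(Y,r)\le\mu_M(Y^r)\le C\,V(Y,r),\qquad
 V(Y,r):=\min_{Z\supset Y}\vol(Z)\,r^{d-\dim Z},
\]
where $Z$ runs over the closed orbits containing $Y$, including $Y$ and $M$.
\end{theorem}

As in~\cite{FF14}, we deform the metric, preserving the volume transverse to the
orbit, by maps which are not automorphisms. The difficulty there was to control
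close returns under the deformation. Here we measure close returns by an entropy
defect, and we show that a smoothed version of this defect is concave on the space
of metrics, up to a bounded error. The defect is also invariant under $\Ad(L)$.
Hence it essentially cannot decrease when a metric is replaced by the midpoint of
two of its translates. We repeat this operation until some intermediate closed
orbit has minimal volume, and then the problem splits into two smaller ones. Each
splitting costs only a factor $r^\varepsilon$, so losses do not compound in the
induction.

To obtain Theorem~\ref{thm:main}, we realise the values of the sequence along
short arithmetic progressions modulo $N$ as a closed orbit in an auxiliary
nilmanifold, of dimension $O(dk^3)$. A bias $\delta$ persists along most
progressions of length about $\delta^{-3}$. A refinement of
Theorem~\ref{thm:tubes} then confines the orbit to a closed orbit of small volume,
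from which we read off the horizontal character.

Several ingredients have precedents. Submodular inequalities for anisotropic boxes
are used in homogeneous dynamics by T.~B\'enard and W.~He~\cite{BH}. The passage
from submodularity to midpoint convexity is modelled on discrete convex
analysis~\cite{Mur}, and the splitting along a critical subspace on the theory of
Brascamp--Lieb inequalities~\cite{BCCT}. Lemma~\ref{lem:saturate} is a metric
version of the filtration of Guillemin and Sternberg~\cite{GS}. Making a
nilsequence periodic by enlarging the nilmanifold is due to
F.~Manners~\cite{Man}, and amplification by affine substitutions goes back to
Mordell~\cite{Mor}. The theorem of Green and Tao is used once, in
Lemma~\ref{lem:crude}, where the size of its exponent is irrelevant.

Section~\ref{sec:prelim} collects facts on closed orbits. The concavity theorem is
proved in section~\ref{sec:concave}, and the rescaling is constructed in
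section~\ref{sec:rescale}. They are combined in section~\ref{sec:closed}, which
contains the proof of Theorem~\ref{thm:tubes}. The equidistribution results are
derived in section~\ref{sec:averages}.

\section{Nilmanifolds and closed orbits}\label{sec:prelim}

In this section we fix notation and record a rough approximation lemma. Nilpotent
Lie groups are connected and simply connected. Subgroups other than lattices are
connected, and their Lie algebras are denoted by the corresponding Gothic letters.

\subsection{Covolumes}
Let $\Lambda$ be a lattice in a space with a Euclidean norm $q$. A subspace $\fk$
is \emph{rational} if it is spanned by $\Lambda\cap\fk$. We then write
$v(\fk)=v_q(\fk)$ for the covolume of $\Lambda\cap\fk$ in $\fk$, with $v(0)=1$.
Only finitely many rational subspaces have covolume below a given bound. If
$\fh\subset\fk$ are rational, then $v(\fk)/v(\fh)$ is the covolume of the image of
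$\Lambda\cap\fk$ in $\fk/\fh$. This gives the standard inequalities
\begin{align}
 v(\fh\cap\fk)\,v(\fh+\fk)&\le v(\fh)\,v(\fk),\label{eq:submod}\\
 v(\fk\cap\ker\psi)\,v(\psi\fk)&\le\Vert\psi\Vert^{\dim\psi\fk}\,v(\fk),
 \label{eq:image}
\end{align}
for all rational $\fh,\fk$ and all linear maps $\psi$ which send $\Lambda$ into the
lattice of another Euclidean space.

We refer to~\cite[Chapter 5]{CG} for the following facts. The $\Z$-span $\Lambda$
of $\log\Gamma$ is an $\Ad(\Gamma)$-invariant lattice in $\fg$. We call $\Gamma$ a
\emph{log-lattice} if $\log\Gamma=\Lambda$. Every lattice contains a log-lattice
of finite index. For $x=\Gamma h$ put $\Lambda_x=\Ad(h^{-1})\Lambda$. An orbit
$Y=xK$ is closed if and only if $\fk$ is rational for $\Lambda_x$. In that case $Y$
carries a $K$-invariant probability measure $\mu_Y$, and
$\vol(Y)\asymp_M v(\fk)$, with equality for log-lattices. Since $M$ is compact,
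all covolumes relative to the lattices $\Lambda_x$ are $\gg_M1$.

\subsection{A rough approximation}
We use the following case of~\cite[Theorem~1.16]{GT}. Consider a nilmanifold of
dimension at most $d$ with a $1/\delta$-rational Mal'cev basis, where
$0<\delta<1/2$. Suppose that the average of some function $f$ over
$(xl^n)_{1\le n\le N}$ differs from its integral by more than
$\delta\Vert f\Vert_{\Lip}$. Then there is a non-zero horizontal character $\eta$
with $|\eta|\ll_d\delta^{-O_d(1)}$ and
$\Vert\eta(l)\Vert_\Z\ll_d\delta^{-O_d(1)}/N$. Here the metric and the size of
$\eta$ are those defined by the basis.

\begin{lemma}\label{lem:crude}
There is $B=B(M)$ such that, for every closed orbit $Y$ and every $r\in(0,1/2]$,
some closed orbit $Y_1\supset Y$ satisfies $\vol(Y_1)\le r^{-B}$ and
\begin{equation}\label{eq:crude}
 \Big|\int f\,\D\mu_Y-\int f\,\D\mu_{Y_1}\Big|\le r\Vert f\Vert_{\Lip}
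 \quad\text{for all Lipschitz }f.
\end{equation}
\end{lemma}

\begin{proof}
After a bounded right translation, which changes the metric by a bounded factor,
we may assume that $Y=\Gamma L$. Choose $l\in L$ such that $(\Gamma l^n)$ is
equidistributed in $Y$. Suppose that \eqref{eq:crude} fails for a closed orbit
$Y_1=\Gamma K\supset Y$ of volume at most $R$, where $R\ge1/r$.

By Minkowski's second theorem, $\fk$ has a basis of lattice vectors of length
$\ll R$. By~\cite[Appendix A]{GT}, the nilmanifold $Y_1$ then has an
$R^{O(1)}$-rational Mal'cev basis, whose metric agrees with that of $M$ within a
factor $R^{O(1)}$. The result quoted above applies for all large $N$, with
$\delta=R^{-O(1)}$. It offers only finitely many characters, so one of them
satisfies $\eta(l)\in\Z$. This character is constant modulo $\Z$ on $Y$, hence it
vanishes on $L$. Thus $\Gamma\ker\eta$ is a closed orbit containing $Y$, of
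dimension $\dim Y_1-1$ and of volume $R^{O(1)}$. Starting from $Y_1=M$, we reach
\eqref{eq:crude} after at most $d$ repetitions.
\end{proof}

\section{A concavity theorem}\label{sec:concave}

We introduce a quantity which measures how much a measure is concentrated at the
unit scale of a given metric, and we study its dependence on the metric.

\emph{From here to the end of section~\ref{ss:uniform}, $\Gamma$ is an arbitrary
log-lattice in a group $G$ of dimension at most $d$. Unless otherwise indicated,
implied constants depend only on $d$.} We write $v_q(K)=v_q(\fk)$ and
$\mu_K=\mu_{\Gamma K}$ for a rational subgroup $K$.

\subsection{Local masses}
Let $\mu$ be a Borel probability measure on $M$, and let $\tilde\mu$ be its
$\Gamma$-periodic lift to $G$. A \emph{window} is a bounded, open, symmetric
neighbourhood of the identity in $G$. For a window $U$ and a parameter
$\theta\in(0,1/2]$, put
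\[
 n_U(g)=\tilde\mu(gU),\qquad I(U)=\frac1\theta\log\int_Mn_U^\theta\,\D\mu .
\]
The function $n_U$ descends to $M$, is bounded, and is positive on the support of
$\mu$. The quantity $I(U)$ is non-decreasing in $U$ and in $\theta$.

We often integrate, against a product of periodic measures, a non-negative function
of several variables in $G$ which is invariant under the diagonal action of
$\Gamma$. One variable is then restricted to a fundamental domain, and it does not
matter which.

Let $[V:U]$ be the least number of Borel sets $Z$ with $Z^{-1}Z\subset U$ needed
to cover $V$. For such a set we have $Z\subset gU$ for all $g\in Z$. Therefore
\begin{equation}\label{eq:basic}
 \int_Z\frac{\D\tilde\mu}{n_U}\le1,\qquad
 \int_{hV}\frac{\D\tilde\mu}{n_U}\le[V:U]\quad\text{for all }h\in G.
\end{equation}

\begin{lemma}\label{lem:masses}
Let $U,V$ be windows, and let $S=(U\cup V)^3$. Then
\begin{gather}
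 \int n_V\,n_U^{\theta-1}\,\D\mu\le2[V:U]\int n_U^\theta\,\D\mu,\label{eq:a}\\
 I(V)\le I(U)+\log(2[V:U]),\label{eq:b}\\
 I(U)+I(V)\le I(U^2\cap V^2)+I(S)+2\theta\,[S:U\cap V].\label{eq:c}
\end{gather}
\end{lemma}

\begin{proof}
The left side of \eqref{eq:a} is the integral of $n_U(g)^{\theta-1}$ over the pairs
$(g,h)$ with $h\in gV$. According as $n_U(g)\le n_U(h)$ or not, the integrand is at
most $n_U(h)^\theta/n_U(g)$ or $n_U(g)^\theta/n_U(h)$. So \eqref{eq:a} follows from
\eqref{eq:basic}. H\"older's inequality, applied to
$n_V^\theta=(n_Vn_U^{\theta-1})^\theta(n_U^\theta)^{1-\theta}$, then gives
\eqref{eq:b}.

For \eqref{eq:c}, write $a=n_U$, $b=n_V$, $p=n_{U^2\cap V^2}$ and $s=n_S$. We first
show that
\begin{equation}\label{eq:triple}
 \int\frac{ab}{p\,s^{1-\theta}}\,\D\mu\le\int s^\theta\,\D\mu .
\end{equation}
The left side is the integral of $p(g)^{-1}s(g)^{\theta-1}$ over the triples
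$(g,g_1,g_2)$ with $g_1\in gU$ and $g_2\in gV$. For such a triple,
$g_2\in g_1UV$ and $s(g)\ge\tilde\mu(g_1UV)$. For fixed $g_1,g_2$, the point $g$
ranges over $Z=g_1U\cap g_2V$, and $Z^{-1}Z\subset U^2\cap V^2$. By
\eqref{eq:basic}, the integral of $1/p$ over $Z$ is at most $1$. Integration over
$g_2$ leaves $\tilde\mu(g_1UV)^\theta\le s(g_1)^\theta$, which proves
\eqref{eq:triple}.

Put $J=(\int p^\theta\,\D\mu\int s^\theta\,\D\mu)^{1/2}$. Since
\[
 (ab)^{\theta/2}=\Big(\frac{ab}{p\,s^{1-\theta}}\Big)^{\theta/2}
 (p^\theta)^{1/2}(s^\theta)^{(1-\theta)/2},
\]
H\"older's inequality and \eqref{eq:triple} give $\int(ab)^{\theta/2}\,\D\mu\le J$.
Next let $u=n_{U\cap V}$. Both $a$ and $b$ lie between $u$ and $s$, and
$y^{\theta/2}-1\le\theta y^{1/2}$ for $y\ge1$. Hence
$(a^{\theta/2}-b^{\theta/2})^2\le\theta^2su^{\theta-1}$. Using \eqref{eq:a} and
$u\le\min(p,s)$, we obtain
\[
 2\Big(\int a^\theta\,\D\mu\int b^\theta\,\D\mu\Big)^{1/2}
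 \le\int(a^\theta+b^\theta)\,\D\mu\le2J\big(1+\theta^2[S:U\cap V]\big).
\]
Taking logarithms gives \eqref{eq:c}.
\end{proof}

\subsection{Admissible norms}

\begin{definition}
A Euclidean norm $q$ on $\fg$ is \emph{admissible} if the Lie bracket, as an
element of $\fg^*\otimes\fg^*\otimes\fg$, has Euclidean norm at most $1$. For any
Euclidean norm $q$ we put
\[
 U_q=\exp\{Y\in\fg:q(Y)<1\},\qquad I(q)=I(U_q),\qquad D(q)=I(q)+\log v_q(G).
\]
We call $D(q)$ the \emph{defect} of $\mu$.
\end{definition}

If $q$ is admissible, so are its multiples $tq$ with $t\ge1$, its images under
automorphisms, and the norms which it induces on subalgebras and quotient algebras.
By the Baker--Campbell--Hausdorff formula, a product of boundedly many copies of
$U_{q/t}$ lies in $U_{q/O_t(1)}$. Also $\tilde\mu_G(U_q)\asymp1/v_q(G)$.

\begin{lemma}\label{lem:doubling}
Let $q'\le q$ be admissible norms and let $t\ge1$. Then
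\begin{gather*}
 [U_{q'/t}:U_q]\ll_t v_q(G)/v_{q'}(G),\\
 I(q/t)\le I(q)+O_t(1),\qquad D(q')\le D(q)+O(1).
\end{gather*}
If the ratio of two admissible norms lies in $[e^{-\sigma},e^\sigma]$, then the
corresponding values of $I$, and of $D$, differ by $O(1+\sigma)$.
\end{lemma}

\begin{proof}
Choose a constant $C\geq1$ such that $\Omega=U_{Cq}$ satisfies
$\Omega^4\subset U_q$. Take a maximal family of disjoint sets $h\Omega$ with
$h\in U_{q'/t}$. They lie in $U_{q'/O_t(1)}$, and the sets $h\Omega^2$ cover
$U_{q'/t}$. Comparison of Haar measures gives the first bound. The next two follow
from \eqref{eq:b}. For the last assertion, compare both norms with $e^\sigma$ times
one of them.
\end{proof}

A bound on the defect says that sets of large $\mu$-measure have large
neighbourhoods.

\begin{lemma}\label{lem:sets}
Let $q$ be admissible and let $U=U_q$. For every Borel set $E\subset M$,
\begin{equation}\label{eq:sets}
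 \mu(E)\le\big(Ce^{D(q)}\mu_G(EU)\big)^{\theta/(1+\theta)},\qquad C=C(d).
\end{equation}
Conversely, if $\mu(E)\le(e^a\mu_G(EU^2))^{2\theta}$ for all Borel sets $E$, then
$D(q)\le a+O(1/\theta)$.
\end{lemma}

\begin{proof}
Let $\Omega$ be as in the previous proof. By \eqref{eq:basic}, the integral
$\int_{h\Omega}1_E\,n_U^{-1}\,\D\tilde\mu$ is at most $1$, and it vanishes unless
$\Gamma h\in EU$. Integrating over $h$ against $\mu_G$, we get
$\int_En_U^{-1}\,\D\mu\ll v_q(G)\mu_G(EU)$. Now \eqref{eq:sets} follows from
H\"older's inequality
\[
 \mu(E)^{1+\theta}\le\Big(\int_En_U^{-1}\,\D\mu\Big)^\theta\int n_U^\theta\,\D\mu.
\]

For the converse, let $E=\{v_q(G)n_U>t\}$. Then $v_q(G)n_{U^3}>t$ on $EU^2$, while
$\int n_{U^3}\,\D\mu_G=\tilde\mu_G(U^3)\ll1/v_q(G)$. Hence $\mu_G(EU^2)\ll1/t$, and
$\mu(E)\le(Ce^a/t)^{2\theta}$. Integration over $t$ gives
$e^{\theta D(q)}\le2(Ce^a)^\theta$.
\end{proof}

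\subsection{Midpoints}
Two Euclidean norms can be written in suitable coordinates as
$q_0^2=\sum y_i^2$ and $q_1^2=\sum\lambda_i^2y_i^2$, with $\lambda_i>0$. Their
\emph{midpoint} is given by $(q_0\#q_1)^2=\sum\lambda_iy_i^2$. By the
Cauchy--Schwarz inequality, the induced norms of any tensor $\xi$ satisfy
\begin{equation}\label{eq:logconvex}
 \Vert\xi\Vert_{q_0\#q_1}^2\le\Vert\xi\Vert_{q_0}\Vert\xi\Vert_{q_1}.
\end{equation}
In particular, the midpoint of two admissible norms is admissible.

Given $\sigma\ge1$, we put $W=10\sigma^2$ and define the \emph{smoothed defect}
\[
 \bar D(q)=\frac1W\int_W^{2W}D(e^sq)\,\D s .
\]
By Lemma~\ref{lem:doubling}, $\bar D(q)=D(q)+O(\sigma^2)$ for admissible $q$.

\begin{theorem}\label{thm:concave}
Assume that $\theta\le e^{-4d\sigma}$. If $q_0,q_1$ are admissible and
$e^{-\sigma}q_0\le q_1\le e^\sigma q_0$, then
\[
 \bar D(q_0)+\bar D(q_1)\le2\bar D(q_0\#q_1)+O(1),
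\]
where the implied constant does not depend on $\sigma$.
\end{theorem}

\begin{proof}
Choose orthonormal coordinates for $q_0\#q_1$ which diagonalise $q_0$ and $q_1$.
For a real vector $a$, let $q[a]^2=\sum e^{2a_i}y_i^2$, and let $a+s$ denote the
vector $(a_i+s)$. Put
\[
 \phi(a)=I(q[a]),\qquad\bar\phi(a)=\frac1W\int_W^{2W}\phi(a+s)\,\D s .
\]
We have $q_0=q[a]$ and $q_1=q[-a]$ for some $a$ with $|a|_\infty\le\sigma$. The
covolume terms cancel, so we must prove that
$\bar\phi(a)+\bar\phi(-a)\le2\bar\phi(0)+O(1)$.

If $|b|_\infty\le2\sigma$ and $s\ge W$, then $q[b+s]$ is admissible, since the
bracket has norm at most $e^{6\sigma-W}$. Let $b,c$ be two such vectors, and let
$U,V$ be the windows of $q[b+s]$ and $q[c+s]$. Put $q_\vee=q[(b\vee c)+s]$ and
$q_\wedge=q[(b\wedge c)+s]$, where $\vee$ and $\wedge$ denote the coordinatewise
maximum and minimum. For a constant $C=C(d)$,
\[
 U_{q_\vee}\subset U\cap V,\qquad U^2\cap V^2\subset U_{q_\vee/C},\qquad
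 (U\cup V)^3\subset U_{q_\wedge/C}.
\]
By Lemma~\ref{lem:doubling}, the covering number in \eqref{eq:c} is
$O(e^{4d\sigma})$. We apply \eqref{eq:c}, remove the constant $C$ by the same
lemma, and average over $s$. This gives
\begin{equation}\label{eq:supermod}
 \bar\phi(b)+\bar\phi(c)\le\bar\phi(b\vee c)+\bar\phi(b\wedge c)+O(1).
\end{equation}

Suppose that $a\ne0$. Changing its sign if necessary, assume that
$m=\max a_i=|a|_\infty$. Define $a'_i=\min(a_i,m-a_i)$. Then $|a'|_\infty\le m$,
and $a'$ has fewer non-zero coordinates than $a$. For $b=a-m$ and $c=-a$ we have
$b\wedge c=a'-m$ and $b\vee c=-a'$. So \eqref{eq:supermod} reads
\[
 \bar\phi(a-m)-\bar\phi(a'-m)\le\bar\phi(-a')-\bar\phi(-a)+O(1).
\]
By Lemma~\ref{lem:doubling}, $\phi(a+s)-\phi(a'+s)=O(\sigma)$ for $s\ge W-m$.
Shifting the interval of integration by $m$ therefore changes the average of this
difference by $O(\sigma^2/W)=O(1)$. Hence
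\[
 \bar\phi(a)+\bar\phi(-a)\le\bar\phi(a')+\bar\phi(-a')+O(1).
\]
After at most $d$ such steps we arrive at the zero vector.
\end{proof}

\section{The rescaling}\label{sec:rescale}

From now on $\mu=\mu_L$, where $L$ is a rational subgroup. We construct a
deformation of the norm which nearly preserves the volume transverse to $\Gamma L$,
nearly does not decrease the defect, and shrinks some larger closed orbit.

Fix a chain of rational ideals
\begin{equation}\label{eq:chain}
 \fg=\fg_0\supset\fg_1\supset\dots\supset\fg_d=0,\qquad
 [\fg,\fg_i]\subset\fg_{i+1},\quad\dim\fg_i/\fg_{i+1}\le1 .
\end{equation}
Repetitions are allowed, so the chain passes to rational subalgebras and
quotients. For rational $K\supset L$ put
\[
 w_q(K)=\log\big(v_q(K)/v_q(G)\big).
\]
These numbers depend only on the norm induced by $q$ on $\fg/\fl$.

\subsection{Rescaling along the orbit}
Let $\mathcal N_q(g)$ be the number of distinct cosets $\gamma L$, with
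$\gamma\in\Gamma$, which meet $gU_q$. The measure $\tilde\mu_L$ is the sum of the
Haar measures on these cosets, normalised so that $\Gamma\cap L$ has covolume $1$.
If a coset meets $gU_q$ at $h$, then
\[
 hL\cap gU_q\subset h(L\cap U_q^2),\qquad h(L\cap U_q)\subset gU_q^2.
\]
So $n_{U_q}\ll\mathcal N_q/v_q(L)\ll n_{U_q^2}$ for admissible $q$. By
Lemma~\ref{lem:doubling},
\begin{equation}\label{eq:sheets}
 D(q)=\frac1\theta\log\int\mathcal N_q^\theta\,\D\mu_L-w_q(L)+O(1).
\end{equation}
Thus we may lengthen the window in the direction of $L$, provided that the norm
stays admissible.

\begin{lemma}\label{lem:saturate}
Assume that $\fl$ contains no non-zero ideal of $\fg$. For every admissible norm
$q$ there is an admissible norm $q'$ such that:
\begin{enumerate}
\item the norms induced by $q$ and $q'$ on $\fg/\fl$ have bounded ratio;
\item $\Vert\ad X\Vert_{q'}\gg q'(X)$ for all $X\in\fl$;
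\item $D(tq)\le D(tq')+O(1)$ for all $t\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar q(Y)=\dist_q(Y,\fl)$, and define
\[
 p(Y)=\max_{j\ge0}\ \sup_{q(Y_1),\dots,q(Y_j)\le1}
 \bar q\big(\ad Y_1\cdots\ad Y_j\,Y\big).
\]
The kernel of this seminorm is an ideal contained in $\fl$, so $p$ is a norm. We
have $\bar q\le p\le q$, hence $p$ and $q$ induce the same norm on $\fg/\fl$. For
$X\in\fl$ the term $j=0$ vanishes, so
\[
 p(X)=\sup_{q(Y)\le1}p([Y,X])\le\Vert\ad X\Vert_p .
\]

Given $Y,Z\in\fg$, let $Y',Z'$ be their components orthogonal to $\fl$. As $\fl$ is
a subalgebra,
\[
 [Y,Z]\equiv[Y',Z]+[Y,Z']-[Y',Z']\pmod{\fl}.
\]
Since $q(Y')\le p(Y)$ and $q(Z')\le p(Z)$, this gives
$\bar q([Y,Z])\le3p(Y)p(Z)$. The operators $\ad Y_i$ in the definition of $p$ are
derivations, and they do not increase $p$. The Leibniz rule therefore gives
$p([Y,Z])\le3\cdot2^dp(Y)p(Z)$.

By John's theorem there is a Euclidean norm $q'\asymp p$. After multiplication by a
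constant it is admissible, and it satisfies (1) and (2). Finally $q'\le Cq$ for a
constant $C\ge1$, so $\mathcal N_{Ctq}\le\mathcal N_{tq'}$. Now (3) follows from
(1), \eqref{eq:sheets} and Lemma~\ref{lem:doubling}.
\end{proof}

\subsection{Transverse rescaling}
Let $\beta>0$ be sufficiently small in terms of $d$. Put
\[
 \kappa_j=\beta^{j-d}\quad(0\le j\le d),\qquad\sigma=d\kappa_0+1.
\]
We use this $\sigma$ in the definition of $\bar D$, and we assume that
$\theta\le e^{-4d\sigma}$. Implied constants do not depend on $\beta$.

\begin{proposition}\label{prop:step}
Assume that $\fl$ is non-zero and contains no non-zero ideal of $\fg$. For every
admissible norm $q$ there are an admissible norm $q^+$ and a number
$\kappa\in[1/\beta,\kappa_0]$ such that:
\begin{enumerate}
\item $\bar D(q)\le\bar D(q^+)+O(1)$;
\item $-O(\kappa)\le w_{q^+}(K)-w_q(K)\le O(1)$ for all rational $K\supset L$;
\item $w_{q^+}(L)\ge w_q(L)-O(\beta\kappa)$;
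\item $w_{q^+}(LG_i)\le w_q(LG_i)-\kappa/(2d^2)+O(1)$ for some $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\beta\kappa\ge1$, all four conclusions tolerate bounded errors. By
Lemma~\ref{lem:saturate} we may therefore assume that
$\Vert\ad X\Vert\gg q(X)$ on $\fl$. Distances, operator norms and transposes below
refer to $q$.

Let $j$ be the largest index for which some unit vector $X\in\fl$ satisfies
$\dist(X,\fg_j)\le e^{-\kappa_j}$. Then $0\le j<d$. Put $\kappa=\kappa_j$. By
maximality,
\begin{equation}\label{eq:angle}
 \dist(Y,\fg_{j+1})\ge e^{-\beta\kappa}q(Y)\quad\text{for all }Y\in\fl .
\end{equation}
Define
\[
 l=\exp(e^\kappa X),\qquad u=\Ad(l),\qquad q^+=q\,\#\,(q\circ u).
\]
The norm $q^+$ is admissible, and $v_{q^+}(G)=v_q(G)$ because $\det u=1$. We have
$\Vert u^{\pm1}\Vert\le e^{d\kappa+1}\le e^\sigma$, which gives the lower bound in
(2). The measure $\mu_L$ is invariant under right translation by $l$, and
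$U_{q\circ u}=l^{-1}U_ql$. The same holds for all multiples of $q$. Hence
$\bar D(q\circ u)=\bar D(q)$, and (1) follows from Theorem~\ref{thm:concave}.

On $\fg/\fg_{j+1}$ the operator $\ad X$ has norm at most $e^{-\kappa}$, because
$\fg_j$ acts trivially there. So $u^{\pm1}$ has norm at most $e$ on this quotient.
By \eqref{eq:logconvex}, every linear form $\xi$ vanishing on $\fg_{j+1}$ satisfies
$\Vert\xi\Vert_{q^+}\le e^{1/2}\Vert\xi\Vert_q$. Together with \eqref{eq:angle},
this gives
\begin{equation}\label{eq:onl}
 q^+(Y)\ge e^{-1/2-\beta\kappa}q(Y)\quad\text{for all }Y\in\fl,
\end{equation}
and (3) follows.

Write $u=OS$, with $O$ orthogonal and $S$ positive symmetric. Then
$q^+(Y)^2=\langle SY,Y\rangle$. Let $\fh$ be a $u$-invariant subspace, and let
$\Pi$ be the orthogonal projection onto it. The square of the ratio of the volume
elements of $q^+$ and $q$ on $\fh$ is
\[
 \det(\Pi S|_\fh)=\det(\Pi O^{\mathsf T}u|_\fh)=\det(\Pi O^{\mathsf T}|_\fh)\le1 .
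\]
This gives the upper bound in (2).

The subspaces $\fl\cap\fg_i$ and $\fl+\fg_i$ form a complete $u$-invariant flag. In
an orthonormal basis adapted to it, $u$ is upper unitriangular. Let $\rho\in(0,1]$
be the least of the above determinants along this flag. It is the least leading
principal minor of $O^{\mathsf T}$. Gaussian elimination gives
$O^{\mathsf T}=A_-A_0A_+$, with $A_-$ lower unitriangular, $A_0$ diagonal and $A_+$
upper unitriangular. Each non-trivial entry of $A_\pm$ is a minor of
$O^{\mathsf T}$ divided by a leading principal minor, so its modulus is at most
$1/\rho$.

The matrix $S=A_-A_0(A_+u)$ is symmetric. By uniqueness of the triangular
decomposition, $A_+u=A_-^{\mathsf T}$, and so $\Vert u\Vert\ll\rho^{-d}$. On the
other hand,
\[
 e^\kappa\ll\Vert e^\kappa\ad X\Vert=\Vert\log u\Vert\ll\Vert u\Vert^d .
\]
Thus $\rho\ll e^{-\kappa/d^2}$. By \eqref{eq:onl}, the determinants belonging to
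subspaces of $\fl$ are at least $e^{-O(\beta\kappa)}$. For small $\beta$, the
minimum $\rho$ is therefore attained on one of the subspaces $\fl+\fg_i$. This
proves (4).
\end{proof}

\section{Estimates for closed orbits}\label{sec:closed}

We now bound the defect of a closed orbit in terms of the volumes of the closed
orbits which contain it. The induction requires a bound which is uniform in the
lattice and in the norm. Afterwards we specialise to a fixed nilmanifold.

\subsection{A uniform bound on the defect}\label{ss:uniform}
A \emph{minimiser} is a rational subgroup $K$ which minimises $v_q(K)$ subject to
$L\subset K\subset G$. It is \emph{proper} if $K\ne L$ and $K\ne G$. For any
minimiser $K$, put
\[
 \Delta(q)=\log\frac{v_q(G)}{v_q(K)}\ge0,\qquad
 \Phi(q)=\sum_{i=0}^d\log\frac{v_q(LG_i)}{v_q(K)}\ge0 .
\]

\begin{theorem}\label{thm:defect}
For every $d$ and every $\varepsilon>0$ there are $\theta\in(0,1/2]$ and $C>0$ such
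that the defect of $\mu_L$ satisfies
\[
 D(q)\le\Delta(q)+\varepsilon\Phi(q)+C
\]
for all $G$, $\Gamma$, $L$, all chains \eqref{eq:chain} and all admissible norms
$q$.
\end{theorem}

\begin{proof}
We fix $d$ and argue by induction on $2\dim G-\dim L$, for all $\varepsilon$ at
once. The inequality remains true when $\theta$ is decreased, so we may treat
finitely many cases separately. The letter $C$ denotes constants depending on $d$
and $\varepsilon$. If $L=G$ then $D(q)=O(1)$, so assume that $L\ne G$.

\smallskip
\emph{Case 1: there is a proper minimiser $K$.} The induction hypothesis applies to
the pairs $L\subset K$ and $K\subset G$. Their values of $\Delta$ are $0$ and
$\Delta(q)$. Let $\Phi_1$ and $\Phi_2$ be their values of $\Phi$. Since
$\fk\cap(\fl+\fg_i)=\fl+(\fk\cap\fg_i)$, the inequality \eqref{eq:submod} for $\fk$
and $\fl+\fg_i$ gives
\begin{equation}\label{eq:Phi}
 \Phi_1+\Phi_2\le\Phi(q).
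\end{equation}
Use the induction hypothesis and \eqref{eq:sets}, first for $K\subset G$ with the
parameter $\varepsilon$. This gives $\theta_2>0$ such that, for all Borel sets $E$,
\[
 \mu_K(E)\le\big(Ce^{\Delta(q)+\varepsilon\Phi_2}\mu_G(EU_q)\big)^{\theta_2}.
\]
Use them next for $L\subset K$, with the parameter $\varepsilon\theta_2$. This
gives $\theta_1>0$ such that
\[
 \mu_L(E)\le\big(Ce^{\varepsilon\theta_2\Phi_1}\mu_K(EU_q)\big)^{\theta_1}.
\]
By composition and \eqref{eq:Phi},
\[
 \mu_L(E)\le\big(Ce^{\Delta(q)+\varepsilon\Phi(q)}\mu_G(EU_q^2)\big)^{\theta_1\theta_2}.
\]
The converse part of Lemma~\ref{lem:sets} concludes this case.

\smallskip
\emph{Case 2: $\fl$ contains a non-zero ideal.} Then $\fl$ meets the centre of
$\fg$ in a non-zero rational ideal. Pass to the quotient by this ideal, with the
quotient lattice and norm. The function $\mathcal N_q$ and the numbers $w_q(K)$ do
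not change, and hence neither do $\Delta$ and $\Phi$. The result follows from
\eqref{eq:sheets} and the induction hypothesis.

\smallskip
\emph{Case 3: $L$ is trivial.} If $G$ is the only minimiser, replace $q$ by $tq$,
where $t>1$ is the first value at which another minimiser appears. This keeps
$\Delta=0$ and does not increase $\Phi$. By Lemma~\ref{lem:doubling} it decreases
$D$ by at most $O(1)$. In view of Case 1, we may thus assume that $L$ is a
minimiser. Every non-zero lattice vector spans a rational subalgebra, so it has
norm at least $1$. Hence $\mathcal N_q=1$ at the identity, and \eqref{eq:sheets}
gives $D(q)=\Delta(q)+O(1)$.

\smallskip
\emph{Case 4: $\fl$ is non-zero and contains no non-zero ideal.} Starting from
$q_0=q$, apply Proposition~\ref{prop:step} repeatedly, and stop as soon as the norm
has a proper minimiser. Let $q_0,q_1,\dots$ be the norms obtained, and let
$\kappa(t)$ be the number attached to the step from $q_t$ to $q_{t+1}$.

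For a norm without proper minimiser we have
\[
 \Delta=\max\{0,-w(L)\},\qquad\Phi=\sum_iw(LG_i)+(d+1)\Delta .
\]
If neither $q_t$ nor $q_{t+1}$ has a proper minimiser, and if $\beta$ is small,
then the proposition gives
\[
 \Delta(q_{t+1})\le\Delta(q_t)+O(\beta\kappa(t)),\qquad
 \Phi(q_{t+1})\le\Phi(q_t)-\frac{\kappa(t)}{4d^2}.
\]
Since $\Phi\ge0$, the process stops at some norm $q_*$, and
$\sum\kappa(t)\le4d^2\Phi(q)+\kappa_0$. In the last step $\Delta$ and $\Phi$ change
by $O(\kappa_0)$, by part (2) of the proposition. In each step $\bar D$ decreases
by at most $O(1)=O(\beta\kappa(t))$. Therefore
\begin{align*}
 D(q)&\le D(q_*)+O(\beta\Phi(q))+O_\beta(1),\\
 \Delta(q_*)&\le\Delta(q)+O(\beta\Phi(q))+O_\beta(1),\qquad
 \Phi(q_*)\le\Phi(q)+O_\beta(1).
\end{align*}
Choose $\beta$ to be a small multiple of $\min(\varepsilon,1)$. Then choose
$\theta\le e^{-4d\sigma}$ so small that Case~1 holds with the parameter
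$\varepsilon/2$. Applying Case 1 to $q_*$ completes the induction.
\end{proof}

\subsection{Neighbourhoods of closed orbits}
We return to a fixed nilmanifold $M$ of dimension $d$, with an arbitrary lattice.
Implied constants may now depend on $M$.

\begin{corollary}\label{cor:transfer}
Let $Y$ be a closed orbit, let $r\in(0,1]$, and let $E$ be a Borel set with
$\mu_Y(E)\ge1/2$. There is a closed orbit $Z\supset Y$ such that, for every
$\varepsilon>0$,
\[
 \vol(Z)\ll r^{\dim Z-d},\qquad\mu_Z(E^r)\gg_\varepsilon r^\varepsilon,\qquad
 \mu_M(E^r)\gg_\varepsilon r^\varepsilon\vol(Z)\,r^{d-\dim Z}.
\]
\end{corollary}

\begin{proof}
The statement descends from a finite cover, so we may assume that $\Gamma$ is a
log-lattice. Apply Lemma~\ref{lem:crude} with $r/12$ in place of $r$, and test
against the function $\max\{0,1-2\dist(\cdot,E)/r\}$. We obtain a closed orbit
$Y_1=xL\supset Y$ with $\vol(Y_1)\ll r^{-B}$ and $\mu_{Y_1}(E^{r/2})\ge1/4$.

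If $x=\Gamma h$, then left translation identifies $M$ isometrically with
$h^{-1}\Gamma h\backslash G$, and sends $x$ to the identity coset. So
Theorem~\ref{thm:defect} applies with the lattice $\Lambda_x$. We use a chain
\eqref{eq:chain} fixed once and for all; its covolumes do not depend on $x$. Let
$q=C_0|\cdot|/r$, where the constant $C_0\ge2$ makes $C_0|\cdot|$ admissible. Then
$E^{r/2}U_q\subset E^r$.

Let $K$ be a minimiser, and put $Z=xK$. Then
\[
 1\ge e^{-\Delta(q)}\asymp\vol(Z)\,r^{d-\dim Z},
\]
which is the first bound. All covolumes are $\gg1$, so \eqref{eq:submod} gives
$v_q(LG_i)\ll r^{-B-d}$. Hence $\Phi(q)\ll\log(2/r)$. By \eqref{eq:Phi}, the same
bound holds for the pair $L\subset K$, whose $\Delta$ vanishes. Apply
Theorem~\ref{thm:defect}, and \eqref{eq:sets} for the set $E^{r/2}$, to the pairs
$L\subset K$ and $L\subset G$. This gives the second and third bounds.
\end{proof}

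\begin{proof}[Proof of Theorem~\ref{thm:tubes}]
The lower bound is the case $E=Y$ of Corollary~\ref{cor:transfer}. For the upper
bound, let $Z\supset Y$ be a closed orbit. A ball of radius $r/2$ centred on $Z$
meets $Z$ in a set of volume $\gg r^{\dim Z}$. Hence $Z^r$ is covered by
$O(\vol(Z)r^{-\dim Z})$ balls of radius $2r$.
\end{proof}

\section{Bounds on ergodic averages}\label{sec:averages}

In this section we pass from closed orbits to finite polynomial orbits. We fix $M$
and a filtration of degree $k$. Implied constants depend on these data, and not on
the polynomial sequence $g$ or on its length $N$.

\subsection{Polynomial sequences as closed orbits}
Let $\fp_s$ be the space of polynomial maps $\R^s\to\fg$ whose coefficients of
degree $i$ lie in $\fg^{(i)}$. It is a nilpotent Lie algebra under the pointwise
bracket, and it is stable under affine substitutions. We regard
$\mathcal P_s=\exp\fp_s$ as a group of maps $\R^s\to G$.

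Let $G'=\mathcal P_2\rtimes\R^2$, with the product
\[
 (P,y)(P',y')=\big(P\cdot P'(\,\cdot-y),\,y+y'\big).
\]
It is nilpotent, because translations act unipotently on $\fp_2$. The pairs with
$P(\Z^2)\subset\Gamma$ and $y\in\Z^2$ form a lattice $\Gamma'$. Indeed this subgroup
is discrete, and it contains the exponentials of all polynomials with coefficients
in a suitable multiple of $\Lambda$. Put $M'=\Gamma'\backslash G'$, and choose a
Euclidean norm on $\fg'$ for which $\fp_2$ is orthogonal to the standard $\R^2$.

Taking integer and fractional parts coordinatewise, we define a Borel map
\[
 \ev:M'\to M,\qquad\ev\big(\Gamma'(P,y)\big)=\Gamma P(\lfloor y\rfloor).
\]
For $x=\Gamma'(P,y)$ it satisfies
\begin{equation}\label{eq:ev}
 \ev\big(x(P',y')\big)=\ev(x)\,P'(-\{y\})
 \quad\text{whenever }\lfloor y+y'\rfloor=\lfloor y\rfloor .
\end{equation}

Given $g$ and $N$, put
\[
 P_0(n,m)=g(n-Nm),\qquad x_0=\Gamma'(P_0,0),\qquad\xi=(0,(N,1))\in\fg'.
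\]
The element $(P_0,0)$ commutes with $\exp t\xi$. So the orbit $x_0\exp t\xi$ has
period $1$, and
\begin{equation}\label{eq:periodic}
 \ev(x_0\exp t\xi)=\Gamma g\big(\lfloor Nt\rfloor-N\lfloor t\rfloor\big)
 =\Gamma g\big(\lfloor N\{t\}\rfloor\big).
\end{equation}
The next lemma describes the closed orbits which contain this periodic orbit.

\begin{lemma}\label{lem:character}
Let $\fh\subset\fg'$ be a subalgebra which contains $\xi$ and is rational for
$\Lambda'_{x_0}$. Put $R=v(\fh)$ and $\fw=\fh\cap\fp_2$. Then one of the following
holds:
\begin{enumerate}
\item[(a)] $N\ll R$;
\item[(b)] $\{S(z):S\in\fw\}=\fg$ for every $z\in\R^2$;
\item[(c)] there is a horizontal character $\eta$ of $M$, with $0<|\eta|\ll R$,
such that the coefficients of $\eta(g(n))=\sum\alpha_in^i$ satisfy
$\Vert\alpha_i\Vert_\Z\ll RN^{-i}$ for $1\le i\le k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo polynomials with values in $[\fg,\fg]$, we have
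\[
 [(S,y),(S',y')]\equiv(\partial_{y'}S-\partial_yS',0),\quad
 \Ad(P_0,0)(S,y)\equiv(S+\partial_y\log P_0,\,y).
\]
The lattice $\Lambda'=\Ad(P_0,0)\Lambda'_{x_0}$ is fixed and consists of rational
vectors. So there is a fixed integer $m_0\geq1$ such that, for all
$(S,y)\in\Lambda'_{x_0}$ and all horizontal characters $\eta$,
\begin{equation}\label{eq:integral}
 y\in\Z^2\quad\text{and}\quad
 m_0\,\eta\circ(S+\partial_y\log P_0)\in\Z[n,m].
\end{equation}

If the projection of $\fh$ to $\R^2$ is the line through $(N,1)$, then
\eqref{eq:image} gives (a). Assume therefore that $\fh$ projects onto $\R^2$. As
$\fw$ is an ideal of $\fh$, its reduction modulo $[\fg,\fg]$ is stable under
differentiation, hence under translation. So the image $\mathfrak e$ of
$\{S(z):S\in\fw\}$ in $\fg/[\fg,\fg]$ does not depend on $z$. A subalgebra of $\fg$
which maps onto $\fg/[\fg,\fg]$ equals $\fg$. Thus (b) holds unless $\mathfrak e$
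is a proper subspace, which we now assume.

By \eqref{eq:integral}, we may apply \eqref{eq:image} to the map
$S\mapsto m_0S(0)$ modulo $[\fg,\fg]$. This gives $v(\mathfrak e)\ll v(\fw)$. The
horizontal characters vanishing on $\mathfrak e$ form a lattice of covolume
$\asymp v(\mathfrak e)$. By Minkowski's theorem, one of them satisfies
$0<|\eta_0|\ll v(\fw)$. It annihilates all values of all elements of $\fw$.

Choose $\zeta=(S,(1,0))\in\fh$ with $S$ orthogonal to $\fw$, and put
\[
 J=|\zeta\wedge\xi|\ge\max\{1,N|S|\}.
\]
The projection of $\Lambda'_{x_0}\cap\fh$ has some finite index $a$ in $\Z^2$.
Since $(1,0)$ and $(N,1)$ form a basis of $\Z^2$, we have $R=v(\fw)\,aJ$.

As $[\xi,\zeta]\in\fw$, the polynomial $\eta_0\circ S$ is annihilated by
$N\partial_n+\partial_m$. It can thus be written as $\sum s_i(n-Nm)^i$. Looking at
the coefficient of $m^i$, we find
\[
 |s_i|\,N^i\ll|\eta_0|\,|S|\le|\eta_0|\,J/N .
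\]
Moreover $a\zeta\in\Lambda'_{x_0}+\fw$. Write $\eta_0(g(n))=\sum c_in^i$, and set
$m=0$ in \eqref{eq:integral}. We obtain $m_0a(s_{i-1}+ic_i)\in\Z$ for
$1\le i\le k$. The character $\eta=k!\,m_0a\,\eta_0$ therefore satisfies
\[
 |\eta|\ll a\,v(\fw)\le R,\qquad
 \Vert\alpha_i\Vert_\Z\ll a|s_{i-1}|\ll v(\fw)\,aJN^{-i}=RN^{-i}.
\]
This is (c).
\end{proof}

\subsection{Sampling along progressions}
Let $\mathcal A\cong\R^4$ be the space of affine maps $\tau:\R\to\R^2$. It acts on
$\mathcal P_3$ by the substitutions $P(j,z)\mapsto P(j,z-\tau(j))$. Let
$G''=\mathcal P_3\rtimes\mathcal A$. The pairs with $P(\Z^3)\subset\Gamma$ and
$\tau(\Z)\subset\Z^2$ form a lattice $\Gamma''$. The nilmanifold
$M''=\Gamma''\backslash G''$ does not depend on $g$ or $N$, and its dimension
satisfies
\begin{equation}\label{eq:dim}
 d''\le d\binom{k+3}3+4 .
\end{equation}
For each integer $j\ge1$, the formula $\pi_j(P,\tau)=(P(j,\cdot),\tau(j))$ defines
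a homomorphism $G''\to G'$ which sends $\Gamma''$ into $\Gamma'$. Its differential
has norm $O(j^k)$. We also write $\pi_j$ for the differential, and for the induced
map $M''\to M'$.

Regard $P_0$ as an element of $\mathcal P_3$ which does not depend on $j$, and put
$x_0''=\Gamma''(P_0,0)$. Let $L\subset\mathcal A$ consist of the maps
\[
 \tau(j)=(t_1j+t_0)(N,1),\qquad t_0,t_1\in\R .
\]
Then $Y=x_0''L$ is a closed orbit, parametrised by $(t_0,t_1)\in\R^2/\Z^2$. The
variables $t_1j+t_0$ are pairwise independent and uniform modulo $1$. By
\eqref{eq:periodic}, \emph{the maps $\ev\circ\pi_j$ are pairwise independent under
$\mu_Y$, and each has the distribution of $\Gamma g(n)$ for $n$ uniform in
$\{0,\dots,N-1\}$.}

\subsection{General bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At the cost of changing $C$, we may assume that $f$ has zero average, that
$\Vert f\Vert_{\Lip}\le1$, that its mean along the sequence has modulus at least
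$\delta$, and that $\delta$ is smaller than any given constant. For a small
constant $c>0$, put
\[
 H=\lceil100\,\delta^{-3}\rceil,\qquad r=c\,\delta H^{-k}\asymp\delta^{3k+1},\qquad
 F=\frac1H\sum_{j=1}^Hf\circ\ev\circ\pi_j .
\]

Under $\mu_Y$, the mean of $F$ has modulus at least $\delta$, and its variance is at
most $1/H$. Call an index $j\le H$ \emph{bad} at the point $\Gamma''(P,\tau)$ if a
coordinate of $\tau(j)$ lies within $\delta/400$ of an integer. Each index is bad
with probability at most $\delta/100$. Let $E$ be the set of points at which
$|F|\ge3\delta/4$ and at most $\delta H/16$ indices are bad. By the inequalities of
Chebyshev and Markov, $\mu_Y(E)\ge1/2$.

Moving a point of $E$ by less than $r$ multiplies its image under $\pi_j$ on the
right by an element within $O(c\delta)$ of the identity. If $c$ is small and $j$ is
not bad, then by \eqref{eq:ev} the value of $f\circ\ev\circ\pi_j$ changes by at
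most $\delta/8$. The bad indices change $F$ by at most $\delta/8$ in total. Hence
$|F|\ge\delta/2$ on $E^r$.

Apply Corollary~\ref{cor:transfer} in $M''$, with $\varepsilon=1/(6k+2)$. We obtain
a closed orbit $Z=x_0''K$, with $K\supset L$, such that
\begin{equation}\label{eq:Z}
 \vol(Z)\ll r^{\dim K-d''},\qquad\mu_Z\{|F|\ge\delta/2\}\gg\delta^{1/2}.
\end{equation}

For distinct $j,j'\le H$, let $\fk_{jj'}\subset\fg'\times\fg'$ be the image of
$\fk$ under $(\pi_j,\pi_{j'})$, and let
\[
 \fh_{jj'}=\{\zeta\in\fg':(\zeta,0)\in\fk_{jj'}\}.
\]
This subalgebra is rational for $\Lambda'_{x_0}$. It contains $\xi$, because we may
choose $t_0,t_1$ with $t_1j+t_0=1$ and $t_1j'+t_0=0$. The map $(\pi_j,\pi_{j'})$
has norm $O(H^k)=O(1/r)$. Apply \eqref{eq:image} to this map, and then to the
projection onto the second factor. We get
\begin{equation}\label{eq:height}
 v(\fh_{jj'})\ll v(\fk_{jj'})\ll r^{-\dim K}\vol(Z)\ll r^{-d''}\ll\delta^{-A}.
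\end{equation}
The last step uses \eqref{eq:dim}, together with the inequalities
\[
 (3k+1)\binom{k+3}3\le\frac{(k+2)^4}2,\qquad4(3k+1)\le\frac{(k+2)^4}2 .
\]

Suppose that alternative (b) of Lemma~\ref{lem:character} holds for $\fh_{jj'}$.
Let $x$ have law $\mu_Z$, and write $\pi_jx=\Gamma'(P,y)$. The law of
$(\pi_jx,\pi_{j'}x)$ is invariant under $\exp\fw\times\{e\}$, and this group fixes
both $\{y\}$ and $\pi_{j'}x$. By \eqref{eq:ev} and (b), the conditional law of
$\ev(\pi_jx)$ given these two variables is $G$-invariant. It therefore equals
$\mu_M$. Hence $f\circ\ev\circ\pi_j$ and $f\circ\ev\circ\pi_{j'}$ are orthogonal in
$L^2(\mu_Z)$.

If this happened for all pairs, we would have $\int|F|^2\,\D\mu_Z\le1/H$, and so
\[
 \mu_Z\{|F|\ge\delta/2\}\le\frac4{H\delta^2}\le\delta .
\]
For small $\delta$ this contradicts \eqref{eq:Z}. Thus (a) or (c) holds for some
pair. By \eqref{eq:height}, the hypothesis $N\ge C\delta^{-A}$ excludes (a), and
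(c) is the desired conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flows}]
Let $x=\Gamma h$, and write the left side of the inequality as
$2\delta\Vert f\Vert_{\Lip}$. We may assume that $\delta>0$. The sequence
$g(n)=h\exp(nTX/N)$ is polynomial for the lower central series, which has degree
$k$. Its averages are Riemann sums of the ergodic integral, so
Theorem~\ref{thm:main} applies for all large $N$. With $R=C\delta^{-A}$, it gives a
horizontal character such that
\[
 0<|\eta|\le R,\qquad\Vert\eta(X)T/N\Vert_\Z\le R/N .
\]
For $N>2RT|X|$, the second inequality says that $|\eta(X)|\le R/T$. The Diophantine
condition yields $T\ll_XR^{1+\nu}$, that is, $\delta\ll_XT^{-1/((1+\nu)A)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:brackets}]
Let $G$ be the group of upper unitriangular matrices of size $k+1$, and let
$\Gamma$ be its subgroup of integer matrices. Let $g(n)=\mathrm{Id}+nQ$, where $Q$
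has the entries $\alpha_1,-\alpha_2,\dots,-\alpha_k$ just above the diagonal, and
zeros elsewhere. This sequence is polynomial for the lower central series. Every
horizontal character gives $\eta(g(n))=(m\cdot\alpha)n$, with $m\in\Z^k$ and
$|m|\asymp|\eta|$. By Theorem~\ref{thm:main}, averages of Lipschitz functions along
$\Gamma g(n)$, $0\le n<N$, have error $O(\delta\Vert f\Vert_{\Lip})$, where
\[
 \delta=N^{-1/((1+\nu)A)},\qquad A=\tfrac12k(k+1)(k+2)^4\le\tfrac12(k+2)^6 .
\]

Among the first rows of the matrices in a coset $\Gamma h$, exactly one has the
form $(1,t_1,\dots,t_k)$ with $t\in[0,1)^k$. The resulting map $\psi:M\to[0,1)^k$
sends $\mu_M$ to Lebesgue measure. Row reduction gives
\[
 \psi(\Gamma g(n))=(\{b_1(n)\},\dots,\{b_k(n)\}).
\]
Right multiplication acts linearly on first rows. So if $\varphi$ is Lipschitz on
the cube and vanishes on its boundary, then
$\Vert\varphi\circ\psi\Vert_{\Lip}\ll\Vert\varphi\Vert_{\Lip}$.

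Let $\chi(t)=\min\{1,\delta^{-1/2}\dist(t,\partial[0,1]^k)\}$. Taking
$\varphi=\chi$ shows that the average of $1-\chi$ along the sequence is
$O(\delta^{1/2})$. Taking $\varphi=\chi\,e^{2\pi\imath t_k}$ shows that this
function also has average $O(\delta^{1/2})$. The exponential sum is therefore
$O(N\delta^{1/2})$, as claimed.
\end{proof}

\end{document}
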